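\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\Ccal{\mathcal C}
\newcommand\Dcal{\mathcal D}
\newcommand\Hcal{\mathcal H}
\newcommand\Mcal{\mathcal M}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\mm{\mathbf m}
\newcommand\la{\lambda}
\newcommand\Sieg{\mathrm{Siegel}}
\newcommand\thens{\overset{*}{\Longrightarrow}}

\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\theoremstyle{mydef}
\newtheorem{dfn}[equation]{Definition.}
\newtheorem{exa}[equation]{Example.}
\newtheorem{rmk}[equation]{Remark.}

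\begin{document}
\title{The composite numbers are not context-free}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{68Q45, 11A63, 11N05, 11B30}
\keywords{Context-free language, composite numbers, digits of primes,
triangulation, Gowers norm}

\begin{abstract}
A set of positive integers is called context-free if the base $q$ expansions
of its elements form a context-free language. It has been known since 1968
that no infinite set of primes has this property. We show that the set of
composite numbers does not have it either, in any base.

More generally, a context-free set that contains sufficiently many integers
without small prime factors must contain primes, and a grammar in Chomsky
normal form for the composite numbers with $\la$ digits needs more than
$\exp(\la^c)$ variables. For unambiguous context-free sets we obtain a prime
number theorem. The main tool is an estimate for the correlation of the primes
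with products of arbitrary functions of disjoint, sparse sets of digits. It
uses Leng's bound for the Gowers norms of the von Mangoldt function.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $q\ge2$ be an integer and $\Sigma=\{0,\dots,q-1\}$. A set of positive
integers is \emph{context-free} in base $q$ if the expansions of its elements,
written without leading zeros, form a context-free language over $\Sigma$. We
want to know when such a set has to contain a prime, and in particular whether
the set of composite numbers can be context-free.

We shall work with grammars $\Ccal$ in \emph{Chomsky normal form (CNF)}. Such a
grammar has finitely many variables, one of which is the start symbol $S$, and
its rules are of the form $T\vdash U\hat U$ or $T\vdash a$, where $T,U,\hat U$
are variables and $a\in\Sigma$. We write $T\thens w$ if $w$ can be derived from
$T$. The grammar is \emph{unambiguous} if no word has two derivation trees.
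Every context-free language of non-empty words has a grammar in CNF. If the
language is unambiguous, for instance if it is deterministic, then that grammar
can be chosen unambiguous. See {\sc Harrison}~\cite{Ha} for these facts.

\begin{dfn}\label{def:rough}
Let $\la$ be a positive integer and $N=q^\la$. We write $E_\la(\Ccal)$ for the
set of integers $0\le n<N$ whose string of $\la$ digits, leading zeros
included, is generated by $\Ccal$. An integer $2\le n<N$ is \emph{rough} if it
has no prime factor below
$$
z=\exp\bigl((\log N)^{1/10}\bigr).
$$
\end{dfn}

{\sc Minsky and Papert}~\cite{MP} proved that no finite automaton recognizes
the primes. Soon afterwards, {\sc Hartmanis and Shank}~\cite{HS} and
{\sc Sch\"utzenberger}~\cite{Sc} showed that no infinite set of primes is
context-free. Consequently, the composite numbers are not \emph{deterministic}
context-free. General context-free languages are not closed under
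complementation, and to our knowledge the question whether the composite
numbers are context-free has remained open. The difficulty is that one has to
produce a prime from a grammar. Pumping yields only exponentially growing
sequences of integers, in which one does not know how to find primes.

On the arithmetic side, {\sc Mauduit and Rivat}~\cite{MR} determined the
distribution of the sum of digits of primes in residue classes, and
{\sc M\"ullner}~\cite{Mu} extended their method to finite automata.
{\sc Drmota, Mauduit and Rivat}~\cite{DMR} counted primes with a given sum of
digits near the average. Primes with preassigned digits were studied by
{\sc Bourgain}~\cite{Bo} and {\sc Swaenepoel}~\cite{Sw}, and primes with a
missing digit by {\sc Maynard}~\cite{May}; see {\sc Menon}~\cite{Me} for recent
work on Gowers norms of primes with digital restrictions. These results do not
cover general context-free sets. A grammar can relate digits that are far
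apart, for example the first ones with the last ones, and it can do so in a
different way for each word.

Our results hold for every base $q$. Below, $c>0$ is an absolute constant and
$\la$ is large in terms of $q$.

\begin{itemize}
\item The set of composite numbers is not context-free
(Corollary~\ref{cor:composite}.a).
\item A context-free set that contains all products of two distinct primes
contains infinitely many primes. The same holds for any fixed number of factors
(Corollary~\ref{cor:composite}.b).
\item If $\Ccal$ has at most $\exp(\la^c)$ variables and $E_\la(\Ccal)$
contains at least $N\exp(-\la^c)$ rough integers, then it contains primes
(Theorem~\ref{thm:main}). Thus every grammar in CNF for the composite numbers
with $\la$ digits has more than $\exp(\la^c)$ variables
(Corollary~\ref{cor:composite}.c).
\item In an unambiguous context-free set, the weighted number of primes is
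given by the weighted number of rough integers, up to an error
$N\exp(-\la^c)$ and with the usual correction for a Siegel zero
(Theorem~\ref{thm:pnt}).
\end{itemize}

They are deduced from the following two facts, in which a \emph{product set} is
defined by independent, arbitrary conditions on a bounded number of sparse sets
of digits (Definition~\ref{def:scheme}).

\begin{itemize}
\item The set $E_\la(\Ccal)$ is a union of few product sets
(Theorem~\ref{thm:cover}).
\item The primes are distributed over product sets in the same way as the rough
integers, up to the Siegel correction (Theorem~\ref{thm:product}).
\end{itemize}

For the first fact, we view a derivation as a triangulated polygon, following
{\sc Muller and Schupp}~\cite{MS}, with the diagonals labelled by variables as
in {\sc Ceccherini-Silberstein and Woess}~\cite[\S4]{CW}. Exchanging parts of
derivations at fixed positions goes back to {\sc Ogden, Ross and
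Winklmann}~\cite{ORW}; see also {\sc Filmus}~\cite{Fi}. For the second fact, we
use shifts that leave prescribed digits unchanged. This idea is due to Mauduit
and Rivat, and {\sc Spiegelhofer}~\cite{Sp} iterated it to arrive at Gowers
norms. The replacement of functions by dual functions is a device that appears
in {\sc Peluse and Prendiville}~\cite{PP} and {\sc Manners}~\cite{Ma}. Apart
from classical results, the arithmetic input consists of two theorems of
{\sc Leng}~\cite{Le} and {\sc Tao and Ter\"av\"ainen}~\cite{TT}, which are
stated in \S\ref{sec:primes}.

Throughout, $N=q^\la$ with $\la$ large. The letter $C$ and all implied
constants depend at most on $q$, unless indicated otherwise. Intervals $[a,b)$
are sets of integers, $\E$ denotes an average or expectation,
$e(\alpha)=e^{2\pi i\alpha}$, and $\|\alpha\|$ is the distance from $\alpha$ to
$\Z$. As usual, $\tau$, $\mu$ and $\Lambda$ are the divisor, M\"obius and von
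Mangoldt functions.

\section{Triangulations and product sets}\label{sec:cover}

We write $n\in[0,N)$ as $n=\sum_{i\in[0,\la)}n_iq^i$ and refer to the indices
$i$ as \emph{positions}. For the rest of the paper,
$$
r=960\qquad\text{and}\qquad s=5r\log_2\la .
$$

\begin{dfn}\label{def:scheme}
A set $P$ of positions is \emph{sparse} if for every integer $t\ge0$,
$$
|P\cap[0,t)|\le \frac t{20}+2^{10}\quad\text{and}\quad
|P\cap[\la-t,\la)|\le \frac t{20}+2^{10}.
$$
A \emph{scheme} is a partition of $[0,\la)$ into at most $s$ intervals, the
\emph{blocks}, together with a colouring of the blocks by $1,\dots,r$ such that
the union $P_j$ of the blocks of colour $j$ is sparse for each $j$. Colours may
remain unused.

For a block $I=[a_I,b_I)$, let $Q_I=q^{|I|}$ and
$n_I=\sum_{i\in I}n_iq^{i-a_I}$. We set
$$
\Gamma_j=\prod_{I\subset P_j}\Z/Q_I\Z\qquad\text{and}\qquad
\pi_j(n)=(n_I)_{I\subset P_j}\in\Gamma_j\,.
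$$
A \emph{product function} on $[0,N)$ is one of the form
$$
F(n)=f_1\bigl(\pi_1(n)\bigr)\cdots f_r\bigl(\pi_r(n)\bigr)
$$
for some scheme, where $f_j:\Gamma_j\to\mathbb C$ and $|f_j|\le1$. We put $F=0$
outside $[0,N)$. If the $f_j$ are indicator functions, then the support of $F$
is a \emph{product set}.
\end{dfn}

The map $(\pi_1,\dots,\pi_r)$ is a bijection from $[0,N)$ onto the group
$\Gamma=\Gamma_1\times\dots\times\Gamma_r$. It does not respect addition,
because of carries.

\begin{thm}\label{thm:cover}
If $\Ccal$ is in CNF and has $V$ variables, then $E_\la(\Ccal)$ is a union of
at most $\bigl((\la+1)V\bigr)^s$ product sets. If $\Ccal$ is unambiguous, then
the union can be chosen disjoint.
\end{thm}

\begin{proof}
By reversing all rules, we may suppose that the digits are written in the order
$n_0n_1\cdots n_{\la-1}$.

\smallskip\noindent
\emph{Construction of the marks.} Cut $[0,\la)$ at the points $2^i$ and
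$\la-2^i$, where $1\le2^i\le\la/4$. This gives at most $2\log_2\la$ intervals,
which we call \emph{zones}. In each zone $Z$ we mark the first position, and
from there on every $(\lfloor|Z|/480\rfloor+1)$-th position. A zone receives at
most $480$ marks, so the set $\Mcal$ of all marks has at most $s/5$ elements. A
non-empty interval without marks lies in a single zone $Z$ and has length at
most $|Z|/480$.

\smallskip\noindent
\emph{Construction of the pieces.} Consider the polygon with vertices
$0,\dots,\la$. We identify the edge between vertices $i<k$ with the interval
$[i,k)$. The side $[i,i+1)$ carries the digit $n_i$, and $[0,\la)$ is the
\emph{base}. A derivation tree for $n$ is the same as a triangulation whose
edges are labelled by variables, subject to three conditions. The base has
label $S$. If a triangle has label $T$ on its long edge $[i,k)$ and labels
$U,\hat U$ on its short edges $[i,j),[j,k)$, then $T\vdash U\hat U$ is a rule.
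If the side $[i,i+1)$ has label $T$, then $T\vdash n_i$ is a rule.

Call a triangle \emph{branching} if both its short edges contain a mark. There
are $|\Mcal|-1$ such triangles. The \emph{shape} of the derivation consists of
the branching triangles with their labels, and the labels of the marked sides.
The number of possible shapes is at most
$\bigl((\la+1)V\bigr)^{4|\Mcal|}\le\bigl((\la+1)V\bigr)^s$.

An \emph{entrance} is the base or a short edge of a branching triangle. An
\emph{exit} is a marked side or the long edge of a branching triangle. Start at
an entrance $[i,k)$ with label $T$. As long as the current edge is not an exit,
it is the long edge of a triangle in which exactly one short edge contains
marks, and we pass to that edge. We arrive at the unique exit
$[i',k')\subset[i,k)$ that contains the same marks as $[i,k)$. If its label is
$T'$, then
\begin{equation}\label{eq:corridor}
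T\thens n_i\cdots n_{i'-1}\;T'\;n_{k'}\cdots n_{k-1}\,.
\end{equation}
The set $[i,i')\cup[k',k)$ is called a \emph{piece}. Each marked position is
also a piece. The pieces depend only on the shape and partition $[0,\la)$. We
take their non-empty constituent intervals as blocks, of which there are at
most $2(2|\Mcal|-1)+|\Mcal|\le s$.

An integer $n$ has a derivation of the given shape if and only if
\eqref{eq:corridor} holds for each entrance, and $T\vdash n_i$ is a rule for
each marked side $[i,i+1)$ with label $T$. Indeed, any derivations witnessing
these conditions can be glued to the branching triangles. This creates no
further branching triangle, since the two intervals in \eqref{eq:corridor}
contain no marks. Each condition involves the digits of one piece only. Hence
the integers with a derivation of this shape form a product set, provided that
we can colour the pieces so that all colour classes are sparse.

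\smallskip\noindent
\emph{Colouring the pieces.} We colour the pieces one after the other. A colour
is \emph{full} in a zone $Z$ if it has already been given to more than
$|Z|/480$ positions of $Z$. Fewer than $480$ colours are full in any zone, and
a piece meets at most two zones. So we can give it a colour that is full in
neither. If $|Z|\ge480$, then a piece has at most $2|Z|/480$ positions in $Z$.
In the end, each colour therefore occupies at most $3|Z|/480$ positions of $Z$.
The zones with $|Z|<480$ have total length at most $2^{10}$.

The zones meeting $[0,t)$ have total length at most $8t$: they are contained in
$[0,2t)$ unless $t>\la/8$. Thus $|P_j\cap[0,t)|\le t/20+2^{10}$, and the same
argument applies at the other end.

\smallskip

We obtain one product set for each shape that occurs. If $\Ccal$ is
unambiguous, then each $n\in E_\la(\Ccal)$ has only one shape.
\end{proof}

\section{Multiples with vanishing digits}\label{sec:count}

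In this section and the next, we fix a scheme and a parameter $\eta$ with
\begin{equation}\label{eq:eta}
N^{-1/30}\le\eta\le1/\la\,.
\end{equation}
Let $P$ be a colour class or a union of two. Then $P\cap[0,t)$ and
$P\cap[\la-t,\la)$ have at most $t/10+2^{11}$ elements. We set
$$
B(P)=\bigl\{x\in\Z:\ \|xq^{-b_I}\|\le 1/Q_I\ \text{ for all blocks }
I\subset P\bigr\}.
$$
If $n,n'\in[0,N)$ have the same digits in $P$, then $n-n'\in B(P)$, because
their residues modulo $q^{b_I}$ differ by less than $q^{a_I}$. Our aim is to
show that a product of two integers does not lie in $B(P)$ much more often than
one would expect. The relevant set of frequencies is
$$
\Theta(P)=\Bigl\{\,\sum_{I\subset P}k_Iq^{-b_I}\bmod1\ :\ k_I\in\Z,\
|k_I|<Q_I/2\Bigr\}.
$$
Different families $(k_I)$ give different points. To see this, take the highest
block $I$ where they differ, and multiply the difference by $q^{a_I}$. Also,
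$|\Theta(P)|\le q^{|P|}$.

\begin{lem}\label{lem:fejer}
For $x\in\Z$ and $Y\ge1$,
$$
\#\{y\in\Z:|y|\le Y,\ xy\in B(P)\}\le C^s\,Y\,q^{-|P|}\;
\#\{\theta\in\Theta(P):\|x\theta\|\le1/Y\}.
$$
\end{lem}

\begin{proof}
For an integer $Q\ge2$ and $L=\lceil Q/2\rceil$, the Fej\'er kernel
$\sum_{|k|<L}(1-|k|/L)e(k\alpha)$ is non-negative, and it is $\gg Q$ when
$\|\alpha\|\le1/Q$. Multiplying these kernels over the blocks of $P$, we get
$$
1_{B(P)}(xy)\le C^sq^{-|P|}\sum_{\theta\in\Theta(P)}c_\theta\,e(xy\theta),
\qquad 0\le c_\theta\le1,
$$
for all $y\in\Z$. Now sum over $y$ with the weight
$w(y)=\bigl(\frac{\sin(\pi y/2Y)}{\pi y/2Y}\bigr)^2$, which is $\gg1$ for
$|y|\le Y$. By Poisson summation, $\sum_yw(y)e(y\alpha)$ is $O(Y)$ and vanishes
for $\|\alpha\|>1/Y$.
\end{proof}

The next lemma is the reason why sparseness is required at every scale near the
two ends of the word.

\begin{lem}\label{lem:arcs}
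Suppose that $X\ge1$, $Y>2X$ and $XY\ge\eta N/2$. Let $W(\theta)$ be the number
of integers $1\le x\le X$ with $\|x\theta\|\le1/Y$. Then
$$
\sum_{\theta\in\Theta(P)}\bigl(W(\theta)/X\bigr)^{1/2}\ll1/\eta\,.
$$
\end{lem}

\begin{proof}
We first describe how $\Theta(P)$ lies on the circle. Let $u\in[0,\la]$ be an
integer.

\smallskip\noindent
\emph{Claim 1.} The set $\Theta(P)$ is covered by $q^{|P\cap[0,u)|}$ arcs of
length $3q^{-u}$.

\smallskip\noindent
\emph{Proof.} The blocks with $a_I\ge u$ contribute at most
$\sum(q^{-a_I}-q^{-b_I})\le q^{-u}$ in absolute value. A block with $b_I\le u$
contributes one of at most $Q_I$ values. If a block has $a_I<u<b_I$, then its
contribution lies in a union of $q^{u-a_I}$ arcs of length $q^{-u}$.

\smallskip\noindent
\emph{Claim 2.} An arc of length $q^{-u}$ contains at most
$2q^{|P\cap[u,\la)|}$ points of $\Theta(P)$.

\smallskip\noindent
\emph{Proof.} Fix $k_I$ for all blocks with $a_I\ge u$. Let $b=b_I$ if a block
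of $P$ has $a_I<u<b_I$, and $b=u$ otherwise. Different choices of the remaining
$k_I$ contribute different multiples of $q^{-b}$ modulo $1$. At most
$q^{b-u}+1$ of them lead to a point of the arc.

\smallskip

Now let $t\ge1$ be an integer, and let $A_t$ be the number of
$\theta\in\Theta(P)$ with $W(\theta)\ge Xq^{-t}$. Take such a $\theta$. If
$|x\theta-y|\le1/Y$ and $|x'\theta-y'|\le1/Y$ with integers
$1\le x,x'\le X$ and $y,y'$, then $|x'y-xy'|\le2X/Y<1$. So all the fractions
$y/x$ are equal. Their reduced denominator divides each $x$ counted by
$W(\theta)$, so it is at most $X/W(\theta)\le q^t$. The largest such $x$ is at
least $W(\theta)$. Therefore $\theta$ lies within
$$
\frac{q^t}{XY}\le Kq^{t-\la},\qquad K=2/\eta,
$$
of a fraction with denominator at most $q^t$.

Suppose first that $Kq^{3t}\le N$. Then this distance is at most $q^{-2t}$, and
the fractions in question are $q^{-2t}$-separated. By Claim 1 with $u=2t$, only
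$O(q^{t/5})$ of them occur. By Claim 2 with $u=\la-t$, each accounts for
$O(Kq^{t/10})$ points $\theta$. Hence $A_t\ll Kq^{3t/10}$. If $Kq^{3t}>N$, the
same bound follows from $A_t\le q^{|P|}\ll N^{1/10}$. The sum in the lemma is
thus at most $\sum_{t\ge1}q^{-(t-1)/2}A_t\ll K$.
\end{proof}

We shall need this for one multiplier and for two.

\begin{dfn}\label{def:ranges}
Let $M\ge1$ be a power of $2$. A \emph{range of type I} has $k=1$ and
$M\le N^{2/5}$. A \emph{range of type II} has $k=2$ and
$(\eta N)^{1/2}\le M\le N^{4/5}$. In both cases, $\mm=(m_i)_{i\le k}$ runs
through $[M,2M)^k$, and
$$
H=\lfloor\eta N/(2M)\rfloor\ge N^{1/6}/4\,.
$$
For a colour $j$, put $P_{1j}=P_1\cup P_j$, $P_{2j}=P_j$ and
$p_j=\sum_{i\le k}|P_{ij}|$. Finally, let
$$
\kappa_j(\mm)=\#\{d\in\Z:\ |d|\le H,\ dm_i\in B(P_{ij})\text{ for all }
i\le k\}.
$$
\end{dfn}

\begin{pro}\label{pro:count}
In a range of either type, $\ \E_\mm\,\kappa_j(\mm)\le
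C^s\eta^{-2}Hq^{-p_j}$.
\end{pro}

\begin{proof}
For type I, apply Lemma~\ref{lem:fejer} with $x=m_1$ and $Y=H$, and sum over
$m_1$. With $X=2M$, we obtain
$$
\sum_\mm\kappa_j(\mm)\le C^sHq^{-p_j}\sum_{\theta\in\Theta(P_{1j})}W(\theta).
$$
Here $H>4M$ and $2MH\ge\eta N/2$. Since $W/X\le(W/X)^{1/2}$,
Lemma~\ref{lem:arcs} bounds the last sum by $O(M/\eta)$.

For type II, the value $d=0$ contributes $1$ to $\kappa_j(\mm)$. This is
acceptable, as $q^{p_j}\ll N^{3/20}\ll H$. For each $d\ne0$, we count $m_1$ and
$m_2$ separately by Lemma~\ref{lem:fejer}, with $x=d$ and $Y=2M$. We take
$X=H\le M/2$. The number of $0<|d|\le H$ for which both $\|d\theta\|$ and
$\|d\theta'\|$ are at most $1/Y$ does not exceed
$2\bigl(W(\theta)W(\theta')\bigr)^{1/2}$. So the contribution of $d\ne0$ to
$\sum_\mm\kappa_j(\mm)$ is at most
$$
C^sM^2q^{-p_j}\sum_{\theta\in\Theta(P_{1j})}W(\theta)^{1/2}
\sum_{\theta'\in\Theta(P_{2j})}W(\theta')^{1/2}
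\ll C^sM^2q^{-p_j}H\eta^{-2},
$$
again by Lemma~\ref{lem:arcs}.
\end{proof}

\section{Sums of type I and II}\label{sec:sums}

We recall some facts on Gowers norms from {\sc Green and
Tao}~\cite[Appendix B]{GT}. Let $f$ be a complex function on a finite abelian
group $A$. For $\omega\in\{0,1\}^r$, write $f^\omega=f$ if $\omega$ has an even
number of ones, and $f^\omega=\bar f$ otherwise. The \emph{dual function} and
the \emph{Gowers norm} of $f$ are given by
$$
\Dcal f(x)=\E_{y\in A^r}\prod_{\omega\ne0}f^\omega(x+\omega\cdot y)
\qquad\text{and}\qquad
\|f\|_{U^r(A)}^{2^r}=\E_{x\in A}\,f(x)\Dcal f(x).
$$
If $|f|\le1$, then $|\Dcal f|\le1$, and the Gowers--Cauchy--Schwarz inequality
gives
\begin{equation}\label{eq:gcs}
\bigl|\E_{x\in A}\,g(x)\Dcal f(x)\bigr|\le\|g\|_{U^r(A)}
\quad\text{for every }g.
\end{equation}
For $g$ supported in $[1,N]$, the norm $\|g\|_{U^r[N]}$ is defined by the
corresponding sum over all $r$-dimensional parallelepipeds in $\Z$, normalized
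so that the indicator function of $[1,N]$ has norm $1$. It does not change when
$g(n)$ is multiplied by $e(\alpha n)$.

\begin{lem}\label{lem:box}
Let $h_1,\dots,h_r$ be independent random variables with finitely many values.
For each $j$, let $y_j\in A$ be a function of $h_j$ that takes no value with
probability greater than $R/|A|$. Let $b_j$ be a function of $(h_1,\dots,h_r)$
that does not depend on $h_j$, with $|b_j|\le1$. Then
$$
\bigl|\E\,f(y_1+\dots+y_r)\,b_1\cdots b_r\bigr|\le R^r\,\|f\|_{U^r(A)}\,.
$$
\end{lem}

\begin{proof}
If $h_j=y_j$ is uniform on $A$ for each $j$, then $r$ applications of the
Cauchy--Schwarz inequality give the bound $\|f\|_{U^r(A)}$.

In general, for each $j$ and each possible value $y$ of $y_j$, choose
$\sigma_j(y)$ according to the conditional law of $h_j$ given $y_j=y$. Make
these choices independently of each other and of the $y_j$. Then the
$\sigma_j(y_j)$ have the same joint law as the $h_j$. Once the $\sigma_j$ are
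fixed, the $b_j$ become functions of $(y_1,\dots,y_r)$, and $b_j$ does not
depend on $y_j$. Write the expectation as a uniform average over $A^r$, with
the densities $\rho_j(y_j)\le R$ as additional factors. Absorbing $\rho_j/R$
into $b_{j+1}$, with indices modulo $r$, we are back in the first case.
\end{proof}

Let $F$ be a product function for our scheme, with factors $f_1,\dots,f_r$. In
a range of type II, we define
$$
\mathcal A(\mm)=\sup_{J,\alpha}\,
\Bigl|\sum_{n\in J}e(\alpha n)\,F(m_1n)\,\overline{F(m_2n)}\Bigr|,
$$
where $\alpha$ is real and $J$ is an interval of positive integers such that
$m_in<N$ for all $n\in J$ and $i\le k$. In a range of type I, the definition is
the same with the last factor omitted.

\begin{pro}\label{pro:sums}
In a range of either type,
$$
\E_\mm\,\mathcal A(\mm)\ll\frac NM\,\Delta\,,\qquad\text{where}\quad
\Delta=\la^2\eta^{1/2}+\eta^{-Cs}\,\|f_1\|_{U^r(\Gamma_1)}\,.
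$$
\end{pro}

\begin{proof}
For each colour $j$, we shall construct random shifts of $n$ that fix the
factors of that colour, except for $f_1(\pi_1(m_1n))$, while they move
$\pi_1(m_1n)$ almost freely.

\smallskip\noindent
\emph{Construction of the shifts.} The \emph{cell} of $x\in[0,N)$ is the family
$\bigl(\lfloor x_I/(\eta Q_I)\rfloor\bigr)_I$, indexed by all blocks. There are
at most $(2/\eta)^s$ cells. Fix $\mm$, and note that $hm_i<N$ for $h\in[0,H)$.
Given $j$, call $h,h'\in[0,H)$ equivalent if for each $i\le k$, the integers
$hm_i$ and $h'm_i$ have the same cell and, unless $(i,j)=(1,1)$, the same image
under $\pi_j$. Let $\Hcal_j$ be a largest equivalence class. The conditions on
$\pi_j$ involve $p_j-|P_1|$ digits altogether, so that
\begin{equation}\label{eq:class}
|\Hcal_j|\ge H\,(\eta/2)^{2s}\,q^{|P_1|-p_j}.
\end{equation}
Fix $c_j\in\Hcal_j$, let $h_j$ be uniform on $\Hcal_j$, independently for
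$j=1,\dots,r$, and put
$$
u=(h_1-c_1)+\dots+(h_r-c_r).
$$

\smallskip\noindent
\emph{Claim 1.} For all $\mm$ outside a set of proportion at most $r\eta$, none
of the random variables $\pi_1(h_jm_1)$ takes a value with probability greater
than $\eta^{-O(s)}/|\Gamma_1|$.

\smallskip\noindent
\emph{Proof.} If $h,h'\in\Hcal_j$ and $\pi_1(hm_1)=\pi_1(h'm_1)$, then $hm_i$
and $h'm_i$ have the same digits in $P_{ij}$ for each $i\le k$. So $h-h'$ is
counted by $\kappa_j(\mm)$, and each value has probability at most
$\kappa_j(\mm)/|\Hcal_j|$. By Proposition~\ref{pro:count} and Markov's
inequality, $\kappa_j(\mm)\le C^s\eta^{-3}Hq^{-p_j}$ for all $j$, apart from a
proportion $r\eta$ of the $\mm$. The claim now follows from \eqref{eq:class},
since $|\Gamma_1|=q^{|P_1|}$ and $\eta\le1/\la$.

\smallskip

We say that $x\in[0,N)$ is \emph{interior} if
$$
r\eta Q_I\le x_I<Q_I-r\eta Q_I\quad\text{for every block $I$ with }\eta Q_I>1.
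$$
At most $4rs\eta N$ integers in $[0,N)$ are not interior. Fix $J$ and $\alpha$,
and let $\Phi(n)$ be the summand in the definition of $\mathcal A(\mm)$. It is
defined for all $n\in\Z$, and $|\Phi|\le1$.

\smallskip\noindent
\emph{Claim 2.} If $\mm$ satisfies the conclusion of Claim 1 and $m_in$ is
interior for each $i\le k$, then
$|\E\,\Phi(n+u)|\le\eta^{-O(s)}\|f_1\|_{U^r(\Gamma_1)}$.

\smallskip\noindent
\emph{Proof.} Since $h_jm_i$ and $c_jm_i$ have the same cell, the difference
$(h_jm_i)_I-(c_jm_i)_I$ is smaller than $\eta Q_I$ in absolute value. In
particular, it vanishes when $\eta Q_I\le1$. Therefore
$$
(m_in)_I+\sum_{j=1}^r\bigl((h_jm_i)_I-(c_jm_i)_I\bigr)\in[0,Q_I)
$$
for every block $I$. These are then the blocks of $m_i(n+u)$; no carry passes
from one block to the next. Hence, for each colour $l$,
$$
\pi_l\bigl(m_i(n+u)\bigr)=\pi_l(m_in)+
\sum_{j=1}^r\bigl(\pi_l(h_jm_i)-\pi_l(c_jm_i)\bigr)\quad\text{in }\Gamma_l\,.
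$$
If $(i,l)\ne(1,1)$, then the term with $j=l$ is zero by the choice of
$\Hcal_l$. So the factor $f_l\bigl(\pi_l(m_i(n+u))\bigr)$ does not depend on
$h_l$. The phase $e(\alpha(n+u))$ is a product of functions of a single $h_j$
each. We conclude that
$$
\Phi(n+u)=f_1\Bigl(y+\sum_{j=1}^r\pi_1(h_jm_1)\Bigr)\,b_1\cdots b_r\,,
$$
where $y\in\Gamma_1$ is constant and the $b_j$ are as in Lemma~\ref{lem:box}.
That lemma and Claim 1 prove Claim 2.

\smallskip

Since $|u|\le rH$, we have
$$
\sum_{n\in J}\Phi(n)=\sum_{n\in J}\E\,\Phi(n+u)+O(\eta N/M).
$$
We use Claim 2 where it applies, and the bound $|\Phi|\le1$ elsewhere. Since
$|J|\le N/M$, the $\mm$ excluded in Claim 1 contribute $O(\eta N/M)$ to
$\E_\mm\,\mathcal A(\mm)$. The number of pairs $(m,n)$ of positive integers for
which $mn<N$ is not interior is, by the Cauchy--Schwarz inequality, at most
$$
(4rs\eta N)^{1/2}\Bigl(\sum_{1\le x<N}\tau(x)^2\Bigr)^{1/2}
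\ll\la^2\eta^{1/2}N.
$$
These pairs contribute $O(\la^2\eta^{1/2}N/M)$ to the average.
\end{proof}

\section{Primes in product sets}\label{sec:primes}

We use the models for $\Lambda$ from \cite[Definition 2.1]{TT}. With $z$ as in
Definition~\ref{def:rough}, let $\Pi$ be the product of the primes below $z$,
and
$$
\Lambda_z(n)=\frac{\Pi}{\varphi(\Pi)}\,1_{(n,\Pi)=1}\,.
$$
A \emph{Siegel zero} is a real zero $\beta>1-c_0/\log z$ of the $L$-function of
a primitive real character $\chi$ of conductor $v<z$, where $c_0>0$ is a small
absolute constant. There is at most one. We put
$$
\Lambda_\Sieg(n)=\Lambda_z(n)\bigl(1-\chi(n)n^{\beta-1}\bigr)
$$
if it exists, and $\Lambda_\Sieg=\Lambda_z$ otherwise.

Part (a) of the following theorem is due to {\sc Leng}~\cite[\S5]{Le} and rests
on the inverse theorem of {\sc Leng, Sah and Sawhney}~\cite{LSS}; see also
{\sc Matthiesen, Ter\"av\"ainen and Wang}~\cite[Proposition 4.6]{MTW}. Part (b)
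is \cite[Theorem 2.5]{TT}. We need only the norm of order $r=960$.

\begin{thm}\label{thm:cited}
There is an absolute constant $0<\gamma\le1/10$ such that the following
hold.\\[3pt]
{\rm (a)} $\|\Lambda-\Lambda_\Sieg\|_{U^r[N]}\ll
\exp\bigl(-(\log N)^\gamma\bigr)$.\\[3pt]
{\rm (b)} If there is a Siegel zero, then
$\|\Lambda_\Sieg-\Lambda_z\|_{U^r[N]}\ll v^{-\gamma}$.
\end{thm}

\begin{dfn}\label{def:model}
We speak of the \emph{exceptional case} if there is a Siegel zero with
$v\le\exp(\la^{\gamma/2})$. In that case, we set $\nu=\Lambda_\Sieg$ and
$v_*=v$. Otherwise, we set $\nu=\Lambda_z$ and $v_*=1$. Let $G=\Lambda-\nu$ on
$[1,N)$, and $G=0$ elsewhere.
\end{dfn}

By Mertens' theorem, $G\ll\la$. Omitting the point $N$ changes the norms in
Theorem~\ref{thm:cited} by at most a negative power of $N$. Therefore
\begin{equation}\label{eq:Gnorm}
\|G\|_{U^r[N]}\ll
\begin{cases}
\exp\bigl(-(\log N)^\gamma\bigr)&\text{in the exceptional case,}\\
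\exp\bigl(-\gamma\la^{\gamma/2}\bigr)&\text{otherwise.}
\end{cases}
\end{equation}
We also have $\nu\ge0$, and the classical bound
$1-\beta\gg v^{-1/2}(\log v)^{-2}$ \cite[Ch.~14]{Da} shows that
\begin{equation}\label{eq:lower}
\nu(n)\gg1/v_*\quad\text{for every rough }n.
\end{equation}

A product function need not have small correlation with every function of small
Gowers norm, so \eqref{eq:Gnorm} cannot be applied directly. We first use the
multiplicative structure of $G$. For a fixed scheme, write
$$
\langle f_1,\dots,f_r\rangle=\E_{n\in[0,N)}\;G(n)\prod_{j=1}^r
f_j\bigl(\pi_j(n)\bigr).
$$

\begin{pro}\label{pro:control}
Let $\exp(-\la^{1/3})\le\delta\le1/(\la v_*)$. If $|f_j|\le1$ for all $j$ and
$|\langle f_1,\dots,f_r\rangle|\ge\delta$, then
$\|f_j\|_{U^r(\Gamma_j)}\ge\delta^{O(s)}$ for all $j$.
\end{pro}

\begin{proof}
By symmetry, we may take $j=1$. Let $F$ be the product function, let $\eta$
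satisfy \eqref{eq:eta}, and let $\Delta$ be as in Proposition~\ref{pro:sums}.
That proposition, dyadic decomposition and partial summation give
\begin{equation}\label{eq:typeI}
\sum_{m\le N^{2/5}}\Bigl|\sum_{1\le n<N/m}w(n)e(\alpha n)F(mn)\Bigr|
\ll\la N\Delta\max_{1\le n<N}|w(n)|
\end{equation}
for every real $\alpha$ and every real monotone function $w$.

\smallskip\noindent
\emph{The contribution of $\Lambda$.} We apply Vaughan's identity
\cite[Ch.~24]{Da} with both parameters equal to $N^{1/5}$. Up to
$O(\la N^{1/5})$, it expresses $\sum_n\Lambda(n)F(n)$ in terms of three sums.
Two of them have the form $\sum_{m\le N^{2/5}}a_m\sum_nw(n)F(mn)$, where
$a_m\ll\la$ and $w=1$ or $w=\log$. They are $\ll\la^{O(1)}N\Delta$ by
\eqref{eq:typeI}. The third is
$$
\sum_{m,n>N^{1/5}}a_mb_nF(mn),\qquad a_m\ll\la\tau(m),\quad b_n\ll\la\tau(n).
$$
Split both variables into dyadic intervals. For each of the $O(\la^2)$ parts,
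we may assume, after exchanging the variables if necessary, that
$m\in[M,2M)$ and $n<2M$. The part is empty unless $M\le N^{4/5}$. If
$M<(\eta N)^{1/2}$, then $mn<4\eta N$, and the part is
$\ll\la^{O(1)}\eta N$ by the standard bounds for moments of $\tau$. Otherwise
we are in a range of type II. Applying the Cauchy--Schwarz inequality first in
$n$ and then in $\mm$, we bound the square of the part by
\begin{align*}
\Bigl(\sum_{n\le N/M}|b_n|^2\Bigr)\sum_\mm|a_{m_1}a_{m_2}|\,\mathcal A(\mm)
&\ll\la^{O(1)}\,\frac NM\cdot M\Bigl(\sum_\mm\mathcal A(\mm)^2\Bigr)^{1/2}\\
&\ll\la^{O(1)}N^2\Delta^{1/2}.
\end{align*}
In the last step we used $\mathcal A(\mm)\le N/M$ and
Proposition~\ref{pro:sums}.

\smallskip\noindent
\emph{The contribution of $\nu$.} We have $\log N^{1/5}/\log z\asymp\la^{9/10}$.
By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, there are weights
$|\xi_m|\le1$, supported on $m\le N^{1/5}$, such that
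$$
\sum_{1\le n<N}\Bigl|1_{(n,\Pi)=1}-\sum_{m\mid n}\xi_m\Bigr|
\ll N\exp(-\la^{1/2}).
$$
We substitute this divisor sum for $1_{(n,\Pi)=1}$, and recall that
$\Pi/\varphi(\Pi)\ll\la$. The term $\Lambda_z$ then gives a sum covered by
\eqref{eq:typeI}. In the exceptional case, we also get
$$
\frac{\Pi}{\varphi(\Pi)}\sum_m\xi_m\chi(m)m^{\beta-1}
\sum_n\chi(n)n^{\beta-1}F(mn).
$$
Here $\chi(n)$ is a linear combination of the $v$ functions $e(an/v)$ with
coefficients of modulus at most $1$, and $n^{\beta-1}$ is monotone. So
\eqref{eq:typeI} applies once more, with an additional factor $v_*$.

\smallskip

Collecting the estimates, and using $\|f_1\|_{U^r(\Gamma_1)}\le1$, we find
$$
\delta\le\la^{O(1)}\Bigl(v_*\eta^{1/8}
+v_*\eta^{-O(s)}\|f_1\|_{U^r(\Gamma_1)}^{1/4}+\exp(-\la^{1/2})\Bigr).
$$
Take $\eta=\delta^{C_1}$ with a large constant $C_1$, which is compatible with
\eqref{eq:eta}. As $\la v_*\le1/\delta$, the first and the third term together
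contribute less than $\delta/2$. The assertion follows.
\end{proof}

Next, we compare the Gowers norms on $\Gamma$ and on the integers.

\begin{lem}\label{lem:compare}
Let $g$ be supported in $[1,N)$, and regard it also as a function on $\Gamma$.
Then $\|g\|_{U^r(\Gamma)}\le(C\la)^s\,\|g\|_{U^r[N]}$.
\end{lem}

\begin{proof}
For each block $I$, split $[0,Q_I)$ at $\lceil Q_I/2\rceil$. Prescribing the
half that contains $x_I$, for all $I$, partitions $[0,N)$ into at most $2^s$
sets $B$. Let $x,x',y,y'\in B$. Then $|x_I+x'_I-y_I-y'_I|<Q_I$ for each $I$.
Thus $x+x'=y+y'$ holds in $\Gamma$ if and only if all these differences vanish.
Working upwards from the lowest block, one sees that this is also equivalent to
$x+x'=y+y'$ in $\Z$. Parallelepipeds are characterized by such relations on
their two-dimensional faces, so $B$ contains the same ones in both groups. The
two normalizing factors are both of order $N^{r+1}$, whence
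$\|g1_B\|_{U^r(\Gamma)}\ll\|g1_B\|_{U^r[N]}$.

The condition on $x_I$ says that the residue of $x$ modulo $q^{b_I}$ lies in an
interval. Its indicator function is a linear combination of the functions
$e(ax/q^{b_I})$ whose coefficients have absolute sum $O(\la)$. Therefore
$\|g1_B\|_{U^r[N]}\le(C\la)^s\|g\|_{U^r[N]}$, and we sum over $B$.
\end{proof}

\begin{thm}\label{thm:product}
For every product function $F$,
$$
\Bigl|\sum_{1\le n<N}\bigl(\Lambda(n)-\nu(n)\bigr)F(n)\Bigr|
\le\frac N{v_*}\,\exp(-\la^{\gamma/3}).
$$
\end{thm}

\begin{proof}
Put $\delta_0=\exp(-2\la^{\gamma/2})$ in the exceptional case, and
$\delta_0=\exp(-\la^{\gamma/3})$ otherwise. In both cases
$\delta_0\le v_*^{-1}\exp(-\la^{\gamma/3})$. We suppose that
$|\langle f_1,\dots,f_r\rangle|\ge\delta_0$ and derive a contradiction.

\smallskip\noindent
\emph{Claim.} Let $\exp(-\la^{1/4})\le\delta\le\delta_0$, and let
$g_1,\dots,g_r$ be bounded by $1$ with
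$|\langle g_1,\dots,g_r\rangle|\ge\delta$. Given $j$, there is a function
$\phi$ on $\Gamma_j$ with $|\phi|\le1$ such that after replacing $g_j$ by
$\Dcal\phi$, we still have $|\langle g_1,\dots,g_r\rangle|\ge\delta^{O(s)}$.

\smallskip\noindent
\emph{Proof.} We may take $j=1$. Choose $K$ with $1\le K\ll\la$ and $|G|\le K$.
Let $K\phi(y)$ be the average of $G(n)\prod_{l\ge2}g_l(\pi_l(n))$ over all
$n\in[0,N)$ with $\pi_1(n)=y$. Then $|\phi|\le1$, and
$$
\langle f,g_2,\dots,g_r\rangle=K\,\E_{y\in\Gamma_1}\phi(y)f(y)
\quad\text{for every }f.
$$
Taking $f=g_1$, we see that $\E|\phi|^2\ge(\delta/K)^2$. Taking $f=\bar\phi$,
we get $\langle\bar\phi,g_2,\dots,g_r\rangle\ge\delta^2/K\ge\delta^4$.
Proposition~\ref{pro:control} now yields
$\|\phi\|_{U^r(\Gamma_1)}\ge\delta^{O(s)}$. Finally, $f=\Dcal\phi$ gives
$$
\langle\Dcal\phi,g_2,\dots,g_r\rangle=K\|\phi\|_{U^r(\Gamma_1)}^{2^r}
\ge\delta^{O(s)},
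$$
and the claim is proved.

\smallskip

We apply the claim for $j=1,\dots,r$ in turn. This is permitted, because
$s\ll\log\la$ and so $\delta_0^{O(s^r)}\ge\exp(-\la^{1/4})$. We obtain
functions $\phi_j$ with $|\phi_j|\le1$ and
$$
|\langle\Dcal\phi_1,\dots,\Dcal\phi_r\rangle|\ge\delta_0^{O(s^r)}.
$$
On $\Gamma=\Gamma_1\times\dots\times\Gamma_r$, the tensor product of the
$\Dcal\phi_j$ is the dual function of the tensor product of the $\phi_j$. By
\eqref{eq:gcs} and Lemma~\ref{lem:compare},
$$
\|G\|_{U^r[N]}\ge(C\la)^{-s}\,\delta_0^{O(s^r)}\ge\delta_0^{O((\log\la)^r)}.
$$
For large $\la$, this contradicts \eqref{eq:Gnorm} in both cases.
\end{proof}

\section{Primes in context-free sets}\label{sec:final}

We set $c=\gamma/5$. This constant does not depend on the base.

\begin{thm}\label{thm:main}
Let $\la$ be sufficiently large in terms of $q$, and let $\Ccal$ be a grammar
in CNF with at most $\exp(\la^c)$ variables. If $E_\la(\Ccal)$ contains at
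least $N\exp(-\la^c)$ rough integers, then it contains at least
$N\exp(-\la^{1/10})$ primes.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:cover}, $E_\la(\Ccal)$ is a union of
$\exp\bigl(O(\la^c\log\la)\bigr)$ product sets. One of them, say $R$, contains
at least $N\exp(-\la^{\gamma/4})$ rough integers. By \eqref{eq:lower} and
Theorem~\ref{thm:product},
$$
\sum_{n\in R,\ n\ge1}\Lambda(n)\ge\sum_{n\in R,\ n\ge1}\nu(n)
-\frac N{v_*}\exp(-\la^{\gamma/3})\gg\frac N{v_*}\exp(-\la^{\gamma/4}).
$$
Here $v_*\le\exp(\la^{1/20})$. Each prime contributes at most $\log N$, and the
higher prime powers contribute $O(\la N^{1/2})$ in total. So $R$ contains the
asserted number of primes.
\end{proof}

\begin{cor}\label{cor:composite}
Let $q\ge2$ be any base.\\[3pt]
{\rm (a)} The set of composite numbers is not context-free.\\[3pt]
{\rm (b)} Let $k\ge2$. Every context-free set that contains all products of $k$
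distinct primes contains infinitely many primes.\\[3pt]
{\rm (c)} For large $\la$, every grammar in CNF whose words of length $\la$ are
precisely the expansions of the composite numbers with $\la$ digits has more
than $\exp(\la^c)$ variables.
\end{cor}

\begin{proof}
For $i=1,\dots,k-1$, choose a prime between $2^iN^{1/2k}$ and
$2^{i+1}N^{1/2k}$, and let $m$ be their product. Then choose a last prime
between $N/(qm)$ and $N/m$. When $\la$ is large in terms of $q$ and $k$, these
primes are distinct and exceed $z$. By the prime number theorem, we obtain
$\gg_kN/\la^k$ different rough integers with exactly $\la$ digits, each a
product of $k$ distinct primes.

In (b), Theorem~\ref{thm:main} therefore provides a prime with $\la$ digits for
every large $\la$. Statement (a) follows from (b). For (c), use the same count
with $k=2$: a grammar with at most $\exp(\la^c)$ variables would generate a
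prime with $\la$ digits.
\end{proof}

Part (b) also shows that the following sets are not context-free: the integers
with exactly $k$ prime factors, for each $k\ge2$, the integers with an even
number of prime factors, and the integers with $\mu(n)=1$.

For unambiguous grammars, the product sets do not overlap, and we can count the
primes.

\begin{thm}\label{thm:pnt}
Let $E$ be a set of positive integers whose base $q$ expansions form an
unambiguous context-free language. For $\la$ large in terms of $q$ and $E$, and
all integers $1\le x\le N$,
$$
\Bigl|\sum_{n\in E,\ n<x}\Lambda(n)-\sum_{n\in E,\ n<x}\nu(n)\Bigr|
\le N\exp(-\la^c).
$$
\end{thm}

\begin{proof}
The language remains unambiguous if we allow any number of leading zeros. By
Theorem~\ref{thm:cover}, $E\cap[0,N)$ is then a disjoint union of
$\exp\bigl(O_E((\log\la)^2)\bigr)$ product sets. The interval $[0,x)$ is a
disjoint union of at most $q\la$ sets, each defined by prescribing some of the
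highest digits. The intersection of such a set with a product set is a product
set for the same scheme. We apply Theorem~\ref{thm:product} to all these
intersections and add the errors.
\end{proof}

The hypothesis on rough integers in Theorem~\ref{thm:main} cannot be replaced
by positive density among all integers.

\begin{exa}\label{exa:dense}
Fix $y\ge2$, and consider the integers $n>y$ that have a prime factor not
exceeding $y$. This set is ultimately periodic, hence regular in every base,
and it contains no prime. Its density $1-\prod_{p\le y}(1-1/p)$ tends to $1$ as
$y\to\infty$.
\end{exa}

\begin{rmk}\label{rmk:limits}
The constant $c$ is very small, as it comes from the Gowers norm of order
$960$, and we have not tried to optimize it. Theorems~\ref{thm:main} and
\ref{thm:pnt} say nothing about context-free sets with only $O(N^{1-\epsilon})$
elements below $N$, such as the palindromes.
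\end{rmk}

\end{document}
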